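# Bogoliubov's spectrum and Wu's correction for hard spheres, via universality to order ρ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare dilute Bose gases in three dimensions whose repulsive, radial, finite-range interactions have the same scattering length. Hard cores are allowed. The ground state energy densities differ by O(ρ³). In the Gross–Pitaevskii regime, each low-lying eigenvalue differs by O(1/N). Combined with known theorems for smooth potentials, this gives three results for hard spheres: Bogoliubov's excitation spectrum in the Gross–Pitaevskii regime, on the torus and in traps; Wu's logarithmic term on the torus in that regime; and Wu's upper bound in the thermodynamic limit.

## 1. Introduction

Lee, Huang and Yang [LHY] computed, non-rigorously, the low-lying eigenvalues of a dilute gas of hard-sphere bosons. Wu [Wu] found the next, logarithmic, term in the ground state energy. These formulas are expected to depend on the interaction only through its scattering length $a$.

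### Previous results

*Gross–Pitaevskii (GP) regime.* On the torus, the second-order energy and the excitation spectrum were obtained by Boccato, Brennecke, Cenatiempo and Schlein [BBCS] for $V\in L^3$. Trapped gases were treated by Brennecke, Schlein and Schraven [BSS] for $V\in L^3$, and the trapped excitation spectrum by Nam and Triay [NT] for $V\in L^1$. Caraci, Olgiati, Saint Aubin and Schlein [COSS] derived Wu's term on the torus, again for integrable potentials.

For hard spheres, a second-order upper bound on the ground state energy on the torus was proved in [BCOPS], where the general non-integrable case is stated as open. To our knowledge, the hard-sphere excitation spectrum has remained open.

*Thermodynamic limit.* The Lee–Huang–Yang lower bound, including hard cores, is due to Fournais and Solovej [FS]. The upper bound is due to Yau and Yin [YY] for smooth potentials. Basti, Brooks, Cenatiempo, Olgiati and Schlein [BBCOS] proved it in 2026 for hard spheres and general potentials. Together these give universality of the energy density up to $O(\rho^{5/2+\delta})$, for a small $\delta>0$.

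Brooks, Oldenburg, Saint Aubin and Schlein [BOSS] proved Wu's formula as an upper bound for $V\in L^2$. The matching lower bound is open.

### New results

Call $V:\mathbb R^3\to[0,\infty]$ *admissible* if it is measurable, radial and compactly supported, and its scattering length, defined by
$$8\pi a(V)=\inf\Big\{\int 2|\nabla f|^2+Vf^2:\ 1-f\in \dot H^1(\mathbb R^3)\Big\},$$
is positive. Let $\rho=N/L^3$ and
$$H_N(V)=\sum_{i=1}^N\big(-\Delta_i+U(x_i)\big)+\sum_{i<j}V(x_i-x_j)$$
on $\Omega^N$, in one of two settings.

* **Torus:** $\Omega=\mathbb R^3/L\mathbb Z^3$ and $U=0$. Distances are torus distances.
* **Trap:** $\Omega=\mathbb R^3$ and $U(x)=\rho V_{\rm ext}(x/L)$. Here $V_{\rm ext}\ge0$ is continuous, tends to infinity at infinity, and satisfies
$$1+V_{\rm ext}(x)\le C\,(1+V_{\rm ext}(y))\quad\text{for }|x-y|\le1.\tag{1.1}$$

Let $\lambda_1(V)\le\lambda_2(V)\le\dots$ be the min-max values of the quadratic form of $H_N(V)$ on symmetric functions.

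**Theorem 1.** *Let $a_0>0$. There are $c,C>0$, depending only on $a_0$ and $V_{\rm ext}$, such that the following holds. Let $V,W$ be admissible and supported in the unit ball, with $a(V)=a(W)\ge a_0$. Assume $N\ge L$ and $\rho\le c$.*

*(a) We have $|\lambda_1(V)-\lambda_1(W)|\le CN\rho^2$.*

*(b) Put $\mu_n=\rho+\lambda_n(W)-\lambda_1(W)$. If $N\mu_n\le c$, then $|\lambda_n(V)-\lambda_n(W)|\le CN\mu_n^2$.*

Let $\lambda_n^{\rm GP}(V)$ be the bosonic eigenvalues of
$$\sum_i\big(-\Delta_i+V_{\rm ext}(x_i)\big)+\sum_{i<j}N^2V(N(x_i-x_j)),$$
either on $\mathbb R^3$, or on the unit torus with $V_{\rm ext}=0$.

**Corollary 2.** *Let $V,W$ be admissible with $a(V)=a(W)$. For large $N$, and all $n$ with $\zeta:=\lambda^{\rm GP}_n(W)-\lambda^{\rm GP}_1(W)\le cN$,*
$$|\lambda^{\rm GP}_n(V)-\lambda^{\rm GP}_n(W)|\le C(1+\zeta)^2/N .$$

In a trap, let $\varphi>0$ be the normalized minimizer of
$$\mathcal E_{\rm GP}(\varphi)=\int|\nabla\varphi|^2+V_{\rm ext}\varphi^2+4\pi a\varphi^4 .$$
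Let $H_{\rm GP}=-\Delta+V_{\rm ext}+8\pi a\varphi^2-\varepsilon_{\rm GP}$, with $\varepsilon_{\rm GP}$ chosen so that $H_{\rm GP}\varphi=0$. Let $e_j$ be the eigenvalues of
$$\big(H_{\rm GP}^{1/2}(H_{\rm GP}+16\pi a\varphi^2)H_{\rm GP}^{1/2}\big)^{1/2}\quad\text{on }\{\varphi\}^\perp .$$
On the torus, let the $e_j$ be the numbers $\sqrt{|p|^4+16\pi a|p|^2}$, $p\in2\pi\mathbb Z^3\setminus\{0\}$. In both cases let $0=b_1\le b_2\le\dots$ list the finite sums $\sum_j n_je_j$, $n_j\in\mathbb N_0$, with multiplicity.

In the next theorem a trap is assumed to satisfy the hypotheses of [BSS]:

* $0\le V_{\rm ext}\in C^1$ tends to infinity, and $\nabla V_{\rm ext}$ grows at most exponentially.
* $V_{\rm ext}(x+y)\le C(V_{\rm ext}(x)+C)(V_{\rm ext}(y)+C)$.
* $(H_{\rm GP}+1)^{-3/4-\epsilon}e^{-\gamma|x|}$ is Hilbert–Schmidt for all $\epsilon>0$ and some $\gamma>0$.

These hypotheses imply (1.1), and they involve $V$ only through $a$.

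**Theorem 3.** *Let $V$ be admissible with scattering length $a$, for example the hard-sphere potential. There is $\alpha>0$ such that the following hold as $N\to\infty$.*

*(i) On the torus and in a trap, for every fixed $n$,*
$$\lambda_n^{\rm GP}-\lambda_1^{\rm GP}=b_n+O(N^{-\alpha}).$$

*(ii) In a trap,*
$$\lambda_1^{\rm GP}=N\mathcal E_{\rm GP}(\varphi)-4\pi a\|\varphi\|_4^4+E_{\rm Bog}+O(N^{-\alpha}),$$
*where $E_{\rm Bog}$ is the constant of [BSS, Theorem 1.1], which depends only on $a$ and $V_{\rm ext}$.*

*(iii) On the torus,*
$$\lambda_1^{\rm GP}=4\pi a(N-1)+E_{\mathbb T}(a)-64\pi\Big(\frac{4\pi}3-\sqrt3\Big)a^4\,\frac{\log N}N+o\Big(\frac{\log N}{N}\Big),$$
*where $E_{\mathbb T}(a)$ is the second-order constant of [BBCS, COSS].*

Let $e_V(\rho)=\lim\lambda_1(V)/L^3$ be the energy density on the torus in the thermodynamic limit. It is standard that this limit exists and agrees with the one for Dirichlet boundary conditions.

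**Theorem 4.** *If $V,W$ are admissible with $a(V)=a(W)=a$, then for small $\rho$*
$$|e_V(\rho)-e_W(\rho)|\le C\rho^3,\tag{1.2}$$
$$e_V(\rho)\le4\pi a\rho^2\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho a^3\log(\rho a^3)+C\rho a^3\Big].\tag{1.3}$$

Non-universal terms are expected to appear at order $\rho^3$, so (1.2) should be optimal. We do not prove this, nor the lower bound matching (1.3). By (1.2) and scaling, however, that lower bound holds for all admissible potentials as soon as it holds for one.

### Method

The key idea of [BSS] is to factor out the short-scale correlations described by the scattering solution, first for pairs and then for pairs coupled to a third particle. What remains depends only on $a$. The unitary transformations used there start from an uncorrelated state, which forces $V$ to be integrable.

We also factor out the scattering solution, but work along a path of potentials with fixed scattering length. The correlation factor then changes only inside the range of the interaction. The scattering equation cancels the leading term in the Hellmann–Feynman formula, and leaves the renormalized energy of a close pair. We bound this energy by $CN\rho^2$, uniformly in the height of the potential (Proposition 10).

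We also use the following known ideas:

* Dyson's nearest-neighbour cutoff [Dy] and Neumann boxes [LY];
* differential inequalities for densities [HO];
* few-body bounds derived from the eigenvalue equation [LS];
* regularity of the wave function after division by the scattering solution [ESY].

Related Hellmann–Feynman identities appear in the physics literature [WC]. The proof of Theorem 1 uses neither condensation nor any energy expansion.

## 2. Two-body estimates

In Sections 2–4, $V$ is **bounded**, admissible and supported in the unit ball, with $a=a(V)\ge a_0$. Constants depend only on $a_0$ and $V_{\rm ext}$, and **never on $\|V\|_\infty$**. All functions are real. We write $B_R$ for the ball of radius $R$ about the origin, and $V_{ij}=V(x_i-x_j)$. Fix a smooth radial function $0\le\omega\le1$, equal to $1$ on $B_2$ and supported in $B_3$.

Let $h=-2\Delta+V$. The minimizer $f$ defining $a$ is the unique solution of $hf=0$ with $1-f\in\dot H^1$. It lies in $C^1\cap H^2_{\rm loc}$, is radial and nondecreasing, and satisfies $0<f\le1$. For $|r|\ge1$ we have $f(r)=1-a/|r|$. Put
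$$\beta=\nabla f/f,\qquad F(r)=f(\min\{|r|,2\})^{-1/4}.$$
Then $F\ge1$, $F\le2^{1/4}$ outside $B_2$, and $\nabla F=-\frac14\mathbf 1_{B_2}\beta F$.

**Lemma 5.** *For $\phi\in H^1(B_2)$,*
$$\int_{B_2}|\beta|^2\phi^2\le2\int_{B_2}\big(2|\nabla\phi|^2+V\phi^2\big),\tag{2.1}$$
$$2\int_{B_2}|\nabla F|^2\phi^2\le\frac14\int_{B_2}\big(2|\nabla(F\phi)|^2+VF^2\phi^2\big).\tag{2.2}$$

*Proof.* We have $|\beta|^2=V/2-\operatorname{div}\beta$. Multiply by $\phi^2$ and integrate by parts. The boundary term is nonpositive because $f$ is nondecreasing. Hence
$$\int_{B_2}|\beta|^2\phi^2\le\int_{B_2}\Big(\tfrac12V\phi^2+2\phi\,\beta\cdot\nabla\phi\Big)\le\int_{B_2}\Big(\tfrac12V\phi^2+\tfrac12|\beta|^2\phi^2+2|\nabla\phi|^2\Big).$$
This gives (2.1). Applying it to $F\phi$ gives (2.2). ∎

**Lemma 6.** *Let $Q\subset\Omega$ be a cube of side $\ell\ge12$, and let $n_Q$ be the number of particles in $Q$. For $\Phi\in H^1(\Omega^N)$,*
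$$\int\sum_i\mathbf 1_Q(x_i)\Big(|\nabla_i\Phi|^2+\sum_{j\ne i}V_{ij}\Phi^2\Big)\ge c\ell^{-3}\int(n_Q-1)\Phi^2 .$$

*Proof.* Let $Q'$ be the concentric cube of side $\ell/2$. Let $y\in Q'$, and let $\phi\in H^1(Q)$ have mean $\bar\phi$. Use $\bar\phi+\omega(\cdot-y)(\phi-\bar\phi)$ as a trial function in the definition of $a$. With the scale-invariant inequality $\|\phi-\bar\phi\|_{L^6(Q)}\le C\|\nabla\phi\|_{L^2(Q)}$, this gives
$$8\pi a\bar\phi^2\le C\int_Q\big(|\nabla\phi|^2+V(\cdot-y)\phi^2\big).$$
By Poincaré's inequality, $\int_Q\phi^2$ is at most $C\ell^3$ times the right side.

Now take a function $\phi(x_1,x_2)$ on $Q^2$. Apply the last bound in $x_1$, for each $x_2\in Q'$. In $x_2$, use $\int_Q\phi^2\le C\int_{Q'}\phi^2+C\ell^2\int_Q|\nabla\phi|^2$. We obtain
$$\int_{Q^2}\big(|\nabla_1\phi|^2+|\nabla_2\phi|^2+V_{12}\phi^2\big)\ge c\ell^{-3}\int_{Q^2}\phi^2 .$$
Finally, decompose $\Omega^N$ according to which particles lie in $Q$, and group these particles into $\lfloor n_Q/2\rfloor\ge(n_Q-1)/2$ disjoint pairs. ∎

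## 3. Correlation bounds for eigenfunctions

Let $\Psi$ be a normalized, real, symmetric eigenfunction of $H_N=H_N(V)$, with eigenvalue $\lambda$. Put
$$\mu=\rho+\lambda-\lambda_1(V),\qquad\xi=\mu^{-1/2}.$$
We assume that $N\ge L$ and that $\mu$ is smaller than a suitable constant. Then $\xi$ is large and $\xi\le L\le N$. We write $\mathbb E$ for expectation with respect to $\Psi^2$.

Let $H_M$ be the $M$-particle Hamiltonian with the same $\Omega,U,V$. Let $E_M$ be its ground state energy on the full space $L^2(\Omega^M)$, with $E_0=0$. The ground state is unique and positive, hence symmetric. In particular $E_N=\lambda_1(V)$.

**Lemma 7.** *For $1\le k\le7$ we have $0\le\lambda-E_{N-k}\le C\mu$. For every bounded Lipschitz function $J$ on $\Omega^N$,*
$$\sum_{i\le k}\int\Big(|\nabla_i(J\Psi)|^2+\Big(U(x_i)+\sum_{j>i}V_{ij}\Big)J^2\Psi^2\Big)\le\mathbb E\big[C\mu J^2+|\nabla J|^2\big].\tag{3.1}$$

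*Proof.* Let $1\le M\le N$, and let $\Phi$ be the normalized ground state of $H_{M-1}$. On the torus let $\phi_L=L^{-3/2}$. In a trap let $\phi_L=L^{-3/2}\phi(\cdot/L)$, for a fixed normalized $\phi\in C_c^\infty$. Set
$$G=\phi_L(x_M)\min\Big\{1,\big(\min_{j<M}|x_M-x_j|-1\big)_+\Big\}.$$
Then $V_{jM}G=0$ for $j<M$, and $\|G\Phi\|^2\ge1-C\rho$. The equation for $\Phi$ gives
$$\langle G\Phi,(H_M-E_{M-1})G\Phi\rangle=\int\big(|\nabla G|^2+U(x_M)G^2\big)\Phi^2\le C(L^{-2}+\rho)\le C\rho .$$
Thus $0\le E_M-E_{M-1}\le C\rho$, which proves the first claim.

For (3.1), use the identity $\langle J\Psi,(H_N-\lambda)J\Psi\rangle=\mathbb E|\nabla J|^2$, together with $H_{N-k}\ge E_{N-k}$ in the last $N-k$ variables. ∎

We need a weight that controls $U$. On the torus put $m=1$. In a trap put $m(x)=1+(\rho/\mu)\widetilde V_{\rm ext}(x/L)$, where $\widetilde V_{\rm ext}$ is $V_{\rm ext}$ mollified at scale one. By (1.1),
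$$c(\mu+U)\le\mu m\le C(\mu+U),\qquad|\nabla m|\le C\xi^{-1}m.\tag{3.2}$$
Let $m_T=\min\{m,T\}$. Taking $k=1$ and $J=m_T(x_1)^2$ in (3.1) gives $\mathbb E\,m_T(x_1)^5\le C\,\mathbb E\,m_T(x_1)^4$. Hölder's inequality and the limit $T\to\infty$ yield
$$\mathbb E\,m(x_1)^4\le C.\tag{3.3}$$
In particular $U(x_j)\Psi\in L^2$ for all $j$, and so $\Psi\in H^2$.

Define $\rho_k(y_1,\dots,y_k)=N^k\int\Psi(y_1,\dots,y_k,X)^2\,dX$.

**Lemma 8.** *For $2\le k\le7$ and almost every $y_2,\dots,y_k$,*
$$\int m(y)^2\rho_k(y,y+y_2,\dots,y+y_k)\,dy\le CN\mu^{k-1}.$$

*Proof. Step 1: moments of the local particle number.* Fix $y\in\Omega$. Put $\eta(x)=e^{-|x-y|/\xi}$ and $\mathcal N_y=\sum_i\eta(x_i)$. The full gradient satisfies $|\nabla\mathcal N_y|^2\le\mu\mathcal N_y^2$.

For $1\le p\le12$, let $\Phi=\mathcal N_y^{p/2}\Psi$ and $J=\eta(x_1)^{1/2}\mathcal N_y^{p/2}$. Then $|\nabla J|^2\le C\mu J^2$ and
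$$\eta(x_1)|\nabla_1\Phi|^2\le2|\nabla_1(J\Psi)|^2+\mu J^2\Psi^2 .$$
By (3.1) with $k=1$, and by symmetry,
$$\int\sum_i\eta(x_i)\Big(|\nabla_i\Phi|^2+\sum_{j\ne i}V_{ij}\Phi^2\Big)\le C\mu\,\mathbb E\,\mathcal N_y^{p+1}.$$

Tile $\Omega$ by cubes $Q$ of side $\ell\in[\delta\mu^{-1/3},2\delta\mu^{-1/3}]$. For fixed $\delta>0$ and small $\mu$ this is possible, and $12\le\ell\le\xi$. We have
$$\sum_Q(\min_Q\eta)(n_Q-1)\ge e^{-\sqrt3}\mathcal N_y-\ell^{-3}\!\int\eta\ \ge\ e^{-\sqrt3}\mathcal N_y-8\pi\delta^{-3}\xi .$$
Lemma 6 therefore gives
$$\mathbb E\big[(e^{-\sqrt3}\mathcal N_y-8\pi\delta^{-3}\xi)\,\mathcal N_y^p\big]\le C\delta^3\,\mathbb E\,\mathcal N_y^{p+1},$$
with $C$ independent of $\delta$. Fixing $\delta$ small, we get $\mathbb E\,\mathcal N_y^{p+1}\le C\xi\,\mathbb E\,\mathcal N_y^p$.

Let $n_y$ be the number of particles within distance $\xi/2$ of $y$. Since $n_y\le2\mathcal N_y$ and $\int\mathbb E\,\mathcal N_y\,dy\le CN\xi^3$,
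$$\int\mathbb E\,n_y^p\,dy\le CN\xi^{p+2},\qquad1\le p\le13.\tag{3.4}$$

*Step 2: a mean value inequality.* The eigenvalue equation, together with $U,V\ge0$ and $H_{N-k}\ge E_{N-k}$, gives
$$\tfrac12\Delta\rho_k\ge N^k\int\Psi\sum_{i\le k}\Delta_i\Psi\,dX\ge-(\lambda-E_{N-k})\rho_k\ge-C\mu\rho_k .$$
So $\rho_k\cosh(\sqrt{2C\mu}\,t)$ is subharmonic in the $3k+1$ variables $(y_1,\dots,y_k,t)$. The mean value inequality on balls of radius $\xi/2$ gives, almost everywhere,
$$\rho_k(y_1,\dots,y_k)\le C\xi^{-3k}\,\mathbb E[n_{y_1}\cdots n_{y_k}].$$
Apply the Cauchy–Schwarz and Hölder inequalities, jointly in $y$ and in the configuration. The integral in the lemma is then at most
$$C\xi^{-3k}\Big(\int m(y)^4\,\mathbb E\,n_y\,dy\Big)^{1/2}\Big(\int\mathbb E\,n_y^{2k-1}\,dy\Big)^{1/2}.$$
By (3.2)–(3.4), this is at most $C\xi^{-3k}(N\xi^3)^{1/2}(N\xi^{2k+1})^{1/2}=CN\mu^{k-1}$. ∎

**Lemma 9.** *For $2\le k\le7$ and $\mathbf y=(y_2,\dots,y_k)$, let*
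$$A_{\mathbf y}=\{|x_i-x_1-y_i|\le1\text{ for }2\le i\le k\}\subset\Omega^N .$$
*Then*
$$N^k\int_{A_{\mathbf y}}m(x_1)^2F(x_1-x_2)^2\Big(\Psi^2+\sum_{i\le k}|\nabla_i\Psi|^2\Big)\le CN\mu^{k-1}.\tag{3.5}$$
*Moreover,*
$$N^2\int_{|x_1-x_2|\le\xi}\big(|\nabla_1\Psi|^2+|\nabla_2\Psi|^2\big)\le CN\mu^2\xi^3.\tag{3.6}$$

*Proof.* For a small constant $\epsilon>0$, put
$$\eta=m_T(x_1)\exp\Big(-\epsilon\sum_{i=2}^k|x_i-x_1-y_i|\Big),\qquad J=\eta\,F(x_1-x_2),\qquad\Phi=J\Psi .$$
Let $\mathcal T=\sum_{i\le k}\|\nabla_i\Phi\|^2+\int V_{12}\Phi^2$. Apply (2.2) in the relative variable $r=x_1-x_2$, noting that $2|\nabla_r\Phi|^2\le|\nabla_1\Phi|^2+|\nabla_2\Phi|^2$. This gives
$$\mathbb E|\nabla J|^2\le\mathbb E\big[4\eta^2|\nabla F(r)|^2+2F^2|\nabla\eta|^2\big]\le\tfrac12\mathcal T+C(\epsilon^2+\mu)\|\Phi\|^2 .$$
By (3.1), $\mathcal T\le C(\epsilon^2+\mu)\|\Phi\|^2$. On the other hand, Poincaré's inequality in $x_2$, on the ball of radius $3$ about $x_1$, gives
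$$\|\Phi\|^2\le C\mathcal T+C\int_{|x_1-x_2|\ge2}\Phi^2\le C\mathcal T+C\,\mathbb E\,\eta^2 .$$
Fix $\epsilon$ small. For small $\mu$ we conclude, using Lemma 8, that
$$\|\Phi\|^2+\mathcal T+\mathbb E|\nabla J|^2\le C\,\mathbb E\,\eta^2\le CN^{1-k}\mu^{k-1}.$$
Since $J\nabla_i\Psi=\nabla_i\Phi-\Psi\nabla_iJ$, letting $T\to\infty$ proves (3.5).

For (3.6), use (3.1) with $k=2$ and $J=e^{-|x_1-x_2|/\xi}$, and then Lemma 8. ∎

## 4. The energy of a close pair

Write $x_1=z+r/2$, $x_2=z-r/2$ and $X=(x_3,\dots,x_N)$, where $z\in\Omega$ and $r\in\mathbb R^3$. For $|r|<\xi/2$ this change of variables is injective and has Jacobian one, also on the torus. We regard
$$\psi(r)=N\,\Psi(z+r/2,\,z-r/2,\,X)$$
as a function of $r$ with values in $\mathfrak h=L^2(dz\,dX)$. In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\mathfrak h$.

For $|r|<\xi/2$ the eigenvalue equation reads
$$(h+K+P)\psi=\Lambda\psi,\tag{4.1}$$
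where $h$ acts in $r$ and
$$K=-\tfrac12\Delta_z+H_{N-2}-E_{N-2}+\mu\ge\mu,\qquad P=\sum_{j\ge3}(V_{1j}+V_{2j})\ge0,$$
$$\Lambda=\lambda-E_{N-2}+\mu-U(x_1)-U(x_2),\qquad|\Lambda|\le C\mu\,m(x_1).$$
The operator $K$ is self-adjoint on $\mathfrak h$ and does not depend on $r$. For $\tau\in\{0,1\}$ define the nonnegative quadratic forms
$$D_\tau[w](r)=2\|\nabla_rw-\beta w\|^2+\langle w,(K+\tau P)w\rangle .$$
Since $\nabla_rw-\beta w=f\,\nabla_r(w/f)$, these measure the energy left after the scattering solution is factored out.

**Proposition 10.**
$$\int_{B_1}F^2\big(D_1[\psi]+|\langle\psi,\Lambda\psi\rangle|\big)\,dr\le CN\mu^2 .$$

Let $\mathcal D=H^2(\mathbb R^3;\mathfrak h)\cap L^2(\mathbb R^3;\operatorname{Dom}K)$ be the domain of $-2\Delta_r+K$. We first record a weighted energy estimate.

**Lemma 11.** *Let $w\in\mathcal D$ and $\tau\in\{0,1\}$. Suppose that $Z=(h+K+\tau P)w$ vanishes for $|r|>4$. Then*
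$$\int_{B_1}F^2D_\tau[w]\le C\int F^2\|Z\|^2 .$$

*Proof.* Put
$$\mathcal T=\int\Big(2\|\nabla_r(Fw)\|^2+V\|Fw\|^2+F^2\langle w,(K+\tau P)w\rangle\Big)dr .$$
Testing the equation with $F^2w$ and using (2.2), we get
$$\int F^2\langle w,Z\rangle=\mathcal T-2\int|\nabla F|^2\|w\|^2\ge\tfrac34\mathcal T .$$
By Hardy's inequality, $\int_{B_4}\|Fw\|^2\le C\mathcal T$. Hence $\mathcal T\le C\int F^2\|Z\|^2$. On $B_1$ we have $F(\nabla_rw-\beta w)=\nabla_r(Fw)-\frac34\beta Fw$, so (2.1) completes the proof. ∎

*Proof of Proposition 10.* The term containing $\Lambda$ is bounded by (3.5) with $k=2$. We turn to $D_1[\psi]$.

**Step 1: separating the pair from the other particles.** Let
$$\chi=\prod_{j\ge3}\big(1-\omega(x_1-x_j)\big)\big(1-\omega(x_2-x_j)\big).$$
Since $P\chi=0$,
$$D_1[\psi]\le2D_1[(1-\chi)\psi]+2D_0[\chi\psi].\tag{4.2}$$
Let $\iota_j$ be the indicator that $x_j$ lies within distance $3$ of $x_1$ or $x_2$, and let $\nu=\sum_{j\ge3}\iota_j$. With $\Delta$ the Laplacian in all $3N$ variables,
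$$1-\chi\le\nu,\qquad|\nabla_1\chi|+|\nabla_2\chi|\le C\nu,\qquad|\nabla_j\chi|\le C\iota_j\ \ (j\ge3),\qquad|\Delta\chi|\le C\nu^2 .$$

Define three nonnegative functions of $(r,z,X)$, equal to zero for $|r|\ge\xi/2$, and otherwise given by
$$S_1^2=N^2\nu^3\sum_{j\ge3}\iota_j\big(\Psi^2+|\nabla_1\Psi|^2+|\nabla_2\Psi|^2+|\nabla_j\Psi|^2\big),$$
$$S_2=\mu\,m(x_1)|\psi|,\qquad S_3=\xi^{-1}\mathbf 1_{|r|\ge\xi/4}\,|\nabla_r\psi| .$$
Since $\nu$ is an integer, the commutator satisfies $N|[\Delta,\chi]\Psi|\le CS_1$ for $|r|<\xi/2$. The functions
$$u_1=\omega(r)(1-\chi)\psi,\qquad u=\omega(8r/\xi)\chi\psi$$
belong to $\mathcal D$, by the remark after (3.3). From (4.1) and the product rule we obtain the pointwise bounds
$$|(h+K+P)u_1|\le C\,\mathbf 1_{B_3}(r)\,(S_1+S_2),\tag{4.3}$$
$$(h+K)u=S\quad\text{with}\quad|S|\le C(S_1+S_2+S_3).\tag{4.4}$$

**Step 2: size of the sources.** For $4\le\ell\le\xi$, let $\nu_\ell$ be the number of $j\ge3$ with $|x_j-x_1|\le\ell+3$. We claim that
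$$\int_{B_\ell}F^2\big\|(1+\nu_\ell)^{1/2}S_1\big\|^2dr\le CN\mu^2\ell^3(1+\mu\ell^3),\tag{4.5}$$
$$\int_{B_\ell}F^2\|S_2\|^2dr\le CN\mu^3\ell^3,\qquad\int\|S_3\|^2dr\le CN\mu^3\xi^3.\tag{4.6}$$
The bounds (4.6) follow from (3.5) with $k=2$ and from (3.6).

For (4.5), expand $(1+\nu_\ell)S_1^2$ as a sum over at most five indices from $\{3,\dots,N\}$, and group the terms by which indices coincide. Each term has $q$ distinct particles within distance $3$ of $x_1$ or $x_2$, where $1\le q\le4$. These include the particle $j$ that may carry a derivative. There are two cases.

* No further particle appears. By symmetry these terms contribute at most $N^{q+2}$ times an integral over a region covered by $C\ell^3$ sets $A_{\mathbf y}$, with $k=q+2$. By (3.5) the contribution is at most $CN\mu^{q+1}\ell^3$.
* One further particle appears, within distance $\ell+3$ of $x_1$. Now $k=q+3\le7$, and the region is covered by $C\ell^6$ sets $A_{\mathbf y}$. The contribution is at most $CN\mu^{q+2}\ell^6$.

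This proves (4.5). Taking $\ell=4$, and using (4.3) and Lemma 11, we obtain
$$\int_{B_1}F^2D_1[(1-\chi)\psi]\le CN\mu^2,\qquad\int_{B_4}F^2\|S\|^2\le CN\mu^2.\tag{4.7}$$

**Step 3: the distant sources.** For $\ell=8,16,32,\dots$ define
$$T_\ell(z,X)=\int_{\ell/2<|r|\le\ell}|S(r,z,X)|\,dr .$$
This vanishes for $\ell>\xi$.

The source $S_1$ is sparse. Fix $(z,X)$. If $S_1\ne0$, then one of the points $z\pm r/2$ lies within distance $3$ of some $x_j$. Each $j$ allows a set of $r$ of measure at most $C$. For $|r|\le\ell$, only indices with $|x_j-z|\le\ell/2+3$ matter. The number of such indices is at most $\nu_\ell(r,z,X)$, for every $|r|\le\ell$. By Cauchy–Schwarz,
$$\Big(\int_{B_\ell}S_1\,dr\Big)^2\le C\int_{B_\ell}\nu_\ell S_1^2\,dr .$$
For $S_2$ and $S_3$ we use Cauchy–Schwarz on all of $B_\ell$, noting that $S_3$ contributes only if $\ell\ge\xi/4$. Then (4.5) and (4.6) give
$$\|T_\ell\|^2\le CN\mu^2(\ell^3+\mu\ell^6).$$
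Summing over dyadic $\ell\le\xi$,
$$\sum_\ell\ell^{-2}\|T_\ell\|\le C\sqrt N\mu\sum_\ell\big(\ell^{-1/2}+\ell/\xi\big)\le C\sqrt N\mu.\tag{4.8}$$

Let $S_{\rm far}=\mathbf 1_{|r|>4}S$ and $G_t(r)=(8\pi t)^{-3/2}e^{-|r|^2/8t}$. Define
$$v=(-2\Delta_r+K)^{-1}S_{\rm far}=\int_0^\infty e^{-tK}\,(G_t*S_{\rm far})\,dt\ \in\mathcal D .$$
For $|r|\le3$ we have, pointwise in $(z,X)$,
$$|G_t*S_{\rm far}|+t^{1/2}|\nabla G_t*S_{\rm far}|\le Ct^{-3/2}\sum_\ell e^{-c\ell^2/t}\,T_\ell .$$
The operator norm of $K^\gamma e^{-tK}$ is at most $Ct^{-\gamma}$ for $\gamma=0,\frac12,1$, and
$$\int_0^\infty t^{-3/2-\gamma}e^{-c\ell^2/t}\,dt=C_\gamma\,\ell^{-1-2\gamma}.$$
So on $B_3$ the function $v$ is $C^1$ and takes values in $\operatorname{Dom}K$. By (4.8),
$$\sup_{|r|\le3}\Big(\|\nabla_rv(r)\|+\|K^{1/2}v(r)\|+\|Kv(r)\|\Big)\le C\sqrt N\mu.\tag{4.9}$$

**Step 4: inserting the scattering solution.** Put $v_0=v(0)$, $\kappa=(K/2)^{1/2}$ and
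$$Y(r)=\frac a{|r|}e^{-\kappa|r|}v_0 .$$
Then $(-2\Delta_r+K)Y=0$ for $r\ne0$, and $Y$ decays exponentially because $K\ge\mu$. Define
$$\tilde u=\omega fv_0+(1-\omega)(v-Y)\in\mathcal D .$$
Since $hf=0$ and $V(1-\omega)=0$,
$$(h+K)\tilde u=S_{\rm far}+\omega fKv_0+\big(4\nabla\omega\cdot\nabla_r+2(\Delta\omega)\big)d,\qquad d=v-Y-fv_0 .$$
On the shell $2\le|r|\le3$ we have $f=1-a/|r|$, so
$$d=(v-v_0)+\frac a{|r|}\big(1-e^{-\kappa|r|}\big)v_0 .$$
By (4.9) and the bound $\|(1-e^{-\kappa|r|})v_0\|\le|r|\,\|\kappa v_0\|$, we have $\|d\|+\|\nabla_rd\|\le C\sqrt N\mu$ on this shell.

Therefore $Z=(h+K)(u-\tilde u)$ vanishes for $|r|>4$. Using (4.7), (4.9) and $Ff\le C$, we get $\int F^2\|Z\|^2\le CN\mu^2$. Lemma 11 gives
$$\int_{B_1}F^2D_0[u-\tilde u]\le CN\mu^2 .$$
On $B_1$ we have $u=\chi\psi$ and $\tilde u=fv_0$, so that
$$F^2D_0[\tilde u]=F^2f^2\|K^{1/2}v_0\|^2\le CN\mu^2 .$$
Hence $\int_{B_1}F^2D_0[\chi\psi]\le CN\mu^2$. Together with (4.2) and (4.7), this proves the proposition. ∎

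## 5. Proof of Theorem 1

### Bounded potentials

Let $V,W$ be bounded, with scattering solutions $f_V,f_W$ and common scattering length $a$. For $s\in[0,1]$ put
$$f_s=(1-s)f_W+sf_V,\qquad V_s=\frac{2\Delta f_s}{f_s}=\frac{(1-s)Wf_W+sVf_V}{f_s}.$$
Each $V_s$ is bounded, nonnegative, radial and supported in the unit ball. Its scattering solution is $f_s$, so $a(V_s)=a$. Also $V_0=W$ and $V_1=V$.

The map $s\mapsto V_s\in L^\infty$ is real analytic, and $H_N(V_s)$ has compact resolvent. By analytic perturbation theory [Ka, Ch. VII], $s\mapsto\lambda_n(V_s)$ is Lipschitz, and for almost every $s$
$$\frac d{ds}\lambda_n(V_s)=\int\sum_{i<j}\dot V_s(x_i-x_j)\Psi^2=\frac{N-1}{2N}\int\dot V_s(r)\|\psi(r)\|^2dr.\tag{5.1}$$
Here $\Psi$ is a normalized symmetric eigenfunction with eigenvalue $\lambda_n(V_s)$. It can be chosen real because the operators are real.

Fix such an $s\in(0,1)$, and use the notation of Sections 2–4 for the potential $V_s$. In particular $f=f_s$. Let $g=f_V-f_W$ and $\theta=g/f$. Because the scattering lengths agree, $\theta$ vanishes outside $B_1$. Since $|g|\le1$ and $s(1-s)|g|\le f$,
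$$|\theta|\le\frac{|g|^{1/2}}f\le\frac{F^2}{\sqrt{s(1-s)}}\quad\text{on }B_1.\tag{5.2}$$
Differentiating the definition of $V_s$ gives
$$\dot V_sf^2=2(f\Delta g-g\Delta f)=2\operatorname{div}(f^2\nabla\theta).$$
With $\phi=\psi/f$, integration by parts therefore yields
$$\int\dot V_s\|\psi\|^2=-4\int f^2\,\nabla\theta\cdot\langle\phi,\nabla_r\phi\rangle .$$
Next, test (4.1) with $\theta\psi$ and use $hf=0$:
$$2\int f^2\,\nabla\theta\cdot\langle\phi,\nabla_r\phi\rangle+\int\theta\Big(2f^2\|\nabla_r\phi\|^2+\langle\psi,(K+P-\Lambda)\psi\rangle\Big)=0 .$$
Combining the last two equations gives the exact identity
$$\int\dot V_s\|\psi\|^2=2\int\theta\,\big(D_1[\psi]-\langle\psi,\Lambda\psi\rangle\big).\tag{5.3}$$

Put $\mu(s)=\rho+\lambda_n(V_s)-\lambda_1(V_s)$. By (5.1)–(5.3) and Proposition 10,
$$\Big|\frac d{ds}\lambda_n(V_s)\Big|\le\frac{CN\mu(s)^2}{\sqrt{s(1-s)}}\tag{5.4}$$
whenever $\mu(s)$ is below a fixed small constant.

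For $n=1$ we have $\mu(s)=\rho$, and integrating (5.4) proves (a).

For (b), consider an interval $[0,s_0]$ on which $\mu(s)\le2\mu(0)=2\mu_n$. By (5.4), both $\lambda_n$ and $\lambda_1$ vary by at most $CN\mu_n^2$ on this interval. If $N\mu_n$ is small enough, it follows that $\mu(s)\le\frac32\mu_n$ there. By continuity we may take $s_0=1$, which proves (b).

### General potentials

For $0\le t<1$ let $V^{(t)}=t\min\{V,(1-t)^{-1}\}$. These bounded potentials increase to $V$ as $t\uparrow1$.

The function $t\mapsto a(V^{(t)})$ is continuous, because $8\pi|a(V')-a(V'')|\le\|V'-V''\|_1$. It is strictly increasing: for $t<t'$, use the strictly positive minimizer for $V^{(t')}$ as a trial function for $V^{(t)}$. Moreover,
$$a(V^{(t)})\uparrow a(V),\qquad\lambda_n(V^{(t)})\uparrow\lambda_n(V).\tag{5.5}$$

For the first limit, take a weak limit of the minimizers and apply Fatou's lemma.

For the second, note that $\lambda_n(V)<\infty$ at small $\rho$, since the configurations with all distances larger than one form a nonempty open set. The first $n$ orthonormal eigenfunctions for $V^{(t)}$ are thus bounded in the form domain of $H_N(0)$, which embeds compactly in $L^2$. Along a subsequence they converge to an orthonormal family. By lower semicontinuity and Fatou's lemma, each normalized vector in its span has $H_N(V)$-energy at most $\lim_t\lambda_n(V^{(t)})$. The reverse inequality follows from monotonicity. This proves (5.5).

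Now, for $a'\in[a_0/2,a)$, choose $t,t'$ with $a(V^{(t)})=a(W^{(t')})=a'$. As $a'\uparrow a$, both $t$ and $t'$ tend to $1$. Apply the bounded case, with $a_0/2$ in place of $a_0$, and pass to the limit using (5.5). After decreasing $c$, this proves Theorem 1. ∎

## 6. Proofs of the consequences

**Corollary 2.** Choose $R\ge1$ such that $V$ and $W$ are supported in $B_R$. Dilate lengths by $L=N/R$. The GP Hamiltonian becomes $L^2H_N(R^2V(R\,\cdot))$, with trap profile $V_{\rm ext}/R$. We have $N\ge L$, $\rho=RL^{-2}$ and $\mu_n=L^{-2}(R+\zeta)$. Thus $N\mu_n=R^2(R+\zeta)/N$ is small. Theorem 1(b) bounds the difference of the GP eigenvalues by $CL^2N\mu_n^2\le C(1+\zeta)^2/N$. ∎

For the remaining proofs, fix a smooth admissible $W$ with $a(W)=a(V)$. Such a $W$ is obtained by rescaling any nonzero, nonnegative, radial function in $C_c^\infty$.

**Theorem 3.** Statements (i)–(iii) are known for admissible potentials in $L^3$:

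* (i) on the torus is the main theorem of [BBCS];
* (i) in a trap, and (ii), are [BSS, Theorem 1.1 and Section 3.3]; see also [NT] for (i);
* (iii) is the main theorem of [COSS].

They therefore hold for $W$. In particular, $\lambda_n^{\rm GP}(W)-\lambda_1^{\rm GP}(W)$ is bounded for fixed $n$. Corollary 2 gives $\lambda_n^{\rm GP}(V)=\lambda_n^{\rm GP}(W)+O(1/N)$. The displayed terms in (i)–(iii) depend on the interaction only through $a$, so the three statements hold for $V$. ∎

**Theorem 4.** After a fixed rescaling of lengths, divide Theorem 1(a) by $L^3$ and take the thermodynamic limit. This gives (1.2). By [BOSS, Theorem 1], (1.3) holds for admissible potentials in $L^2$, and hence for our smooth $W$. By (1.2) it holds for $V$. ∎
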